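\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage{a4wide}

\newcommand{\IC}{\mathbb{C}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\WW}{\widetilde{W}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\dom}{\mathrm{Dom}}
\newcommand{\Hess}{\mathrm{Hess}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Notation}[Theorem]{Notation}
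\newtheorem{Remark}[Theorem]{Remark}

\begin{document}
\title[Global regularity without exact regularity]{Global regularity without exact regularity in the $\dbar$-Neumann problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega$ be a bounded pseudoconvex domain with smooth boundary. If the Bergman projection and the $\dbar$-Neumann operator of $\Omega$ preserve smoothness up to the boundary, must they preserve every Sobolev space $W^s$? We show that the answer is no, already in $\IC^2$. For every $s_0>1/2$ we construct a domain on which both operators map $W^{s+\varepsilon}$ to $W^s$ for all $s\geq 0$ and $\varepsilon>0$, while the Bergman projection preserves no $W^s$ with $s\geq s_0$. In particular, Condition R does not force the Diederich--Forn{\ae}ss index to be one. Along a sparse sequence of frequencies, the strictly pseudoconvex boundary points act as an infinite potential wall around a set which is not Kac regular, and this destroys exact regularity. Between these frequencies an Aharonov--Bohm effect restores smoothness.
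\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\IC^n$ be a bounded pseudoconvex domain with smooth boundary, $B$ its Bergman projection and $N$ its $\dbar$-Neumann operator on $(0,1)$-forms. Here are three senses in which these operators can respect regularity at the boundary:\vspace{1mm}

(A) \emph{$B$ and $N$ map the $L^2$-Sobolev space $W^s$ to itself for every $s\geq 0$.} This is called \emph{exact regularity}.\vspace{1mm}

(B) \emph{$B$ and $N$ map $W^{s+\varepsilon}$ to $W^s$ for all $s\geq 0$, $\varepsilon>0$.}\vspace{1mm}

(C) \emph{$B$ and $N$ map $C^\infty(\overline\Omega)$ to itself.} This is called \emph{global regularity}. For $B$ it is Condition R, the hypothesis under which Bell and Ligocka \cite{BL} extend biholomorphic maps smoothly to the boundary.\vspace{2mm}

Clearly (A) $\Rightarrow$ (B) $\Rightarrow$ (C). The established routes to (C) all lead through (A). This applies to compactness of $N$ \cite{KN,Cat}, and so also to the recent example of Wang, Yuan and Zhang \cite{WYZ}. It applies as well to plurisubharmonic defining functions and good vector fields \cite{BS91,Str08}, and to the Diederich--Forn{\ae}ss index \cite{LS}. In the negative direction, Barrett \cite{Bar}, building on Kiselman \cite{Kis}, disproved (A) on the worm domains of \cite{DF}. Christ \cite{Chr} then disproved (C) there, by showing that on these particular domains (C) would imply (A). As far as we know, it has remained open whether (C) implies (A) in general; see \cite{BS99,StrICM,Str} for accounts of the subject. We settle this question. For every $s_0>1/2$ we construct a smooth bounded pseudoconvex $\Omega\subset\IC^2$ such that
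\begin{itemize}
\item[(i)] (B) holds, and hence so does (C),
\item[(ii)] $B$ preserves no $W^s$ with $s\geq s_0$, so that (A) fails,
\item[(iii)] the Diederich--Forn{\ae}ss index of $\Omega$ is less than one.
\end{itemize}

Our starting point is the description of infinite potential walls by Bei and G\"uneysu \cite{BG}, which extends work of Stroock \cite{Stro} and of Herbst and Zhao \cite{HZ}. Add to a covariant Schr\"odinger operator a potential that vanishes on an open set and tends to infinity elsewhere. The form domain which survives consists of the Sobolev sections that vanish \emph{almost everywhere} outside the set. Accordingly, the wall stops Brownian motion only when it begins to spend time in the complement, which may be later than its first exit. The set is \emph{Kac regular} if the two times agree.

In the $\dbar$-Neumann problem the strictly pseudoconvex points form such a wall, and the frequency is the coupling constant. We use this on a set which is not Kac regular. We take a Levi flat worm and insert tiny strictly pseudoconvex holes which accumulate at a cross section. The cross section cuts the Levi flat part, but functions in the limiting form domain need not vanish on it. At suitable frequencies the worm therefore reappears, and this gives (ii). Each hole also carries a magnetic flux. One turn around the worm doubles the frequency, and we choose the fluxes so that a fixed proportion of the turns is obstructed, ever more strongly, by the Aharonov--Bohm effect. This gives (i).

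Two further ideas are borrowed. Small holes with fluxes, and frequencies at which all fluxes are nearly integers, were used by Christ and Fu \cite{CF} to study compactness on Hartogs domains. The choice of our fluxes adapts the counting argument of Erd\H{o}s and Kahane \cite{Erd,Kah} for Bernoulli convolutions.

\section{Main result}

We write $\|\cdot\|$ and $\la\cdot,\cdot\ra$ for $L^2$-norms and scalar products, $\|\cdot\|_s$ for the norm of $W^s(\Omega)$, and $\la\xi\ra=(1+\xi^2)^{1/2}$. The operator $N$ is the inverse of the self-adjoint operator associated with the form
$$
Q(u,u')=\la\dbar u,\dbar u'\ra+\la\dbar^*u,\dbar^*u'\ra,\qquad \dom(Q)=\dom(\dbar)\cap\dom(\dbar^*),
$$
on $(0,1)$-forms. The standard results which we use are stated in Section \ref{app}.

\begin{Notation}
Let $\zeta=x+iy$ and $w=t+iv$. The covering map
$$
\Pi:\IC^2\longrightarrow\IC^*\times\IC,\qquad \Pi(\zeta,w)=(e^{2\pi i\zeta},2^\zeta w),
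$$
has the deck transformation $\gamma(\zeta,w)=(\zeta+1,w/2)$ and the Jacobian determinant $\JJ=2\pi i e^{2\pi i\zeta}2^\zeta$. Objects on $\IC^*\times\IC$ are identified with their $\gamma$-invariant lifts. We also let $\gamma$ act on $\IR^3=\IC_\zeta\times\IR_t$. Throughout, we fix
$$
\sigma\in(0,1/2),\qquad \alpha=\sigma\log 2,\qquad R=1+\pi/\alpha,\qquad\text{an integer }Y\geq R+1,
$$
and we put
$$
\ell_j=j^{12},\qquad m_j=3(\ell_1+\dots+\ell_{j-1}).
$$
Note that $\ell_j/m_j\to0$ and $m_j/\ell_j^2\to 0$.
\end{Notation}

The fluxes come from the following lemma, which is proved in Section \ref{seclem}.

\begin{Lemma}\label{arith}
For every sufficiently large integer $\ell$ there is $\theta\in[1,2)\cap2^{-\ell}\IZ$ such that
$$
\sum_{n=0}^{\ell-1}\big(\sin^2(\pi2^n\tau)+\sin^2(\pi2^n\theta\tau)\big)\geq\frac{\ell}{100}\qquad\text{for all }\tau\in[1,2].
$$
\end{Lemma}

\begin{Definition}
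Let $j_0$ be a large integer. For $j\geq j_0$ let $\theta_j$ be given by Lemma \ref{arith} with $\ell=\ell_j$, and let $I_j=[\frac1{j+1},\frac1j]$. Divide $I_j\times[-Y,Y]\subset\IC$ into squares of side $d_j=j^{-2}(j+1)^{-1}$. In the square with centre $c$, mark the two points
$$
p=c-d_j/4\ \text{ with \emph{flux} }\epsilon_p=2^{-m_j},\qquad
p=c+d_j/4\ \text{ with \emph{flux} }\epsilon_p=2^{-m_j}\theta_j .
$$
The set $\PP_j$ of marked points has $O(j^4)$ elements. The \emph{holes} are the open discs of radius $e^{-\ell_j}$ about the points $p+n$, where $j\geq j_0$, $p\in\PP_j$, $n\in\IZ$. The complement of their union is a closed set $K\subset\IC$.
\end{Definition}

Next we build a potential for these fluxes. The entire function
$$
h(\zeta)=c_0\,\zeta\exp\int_0^\zeta\frac{e^{-a^2}-1}{a}\,da
$$
is odd, vanishes only at $0$, and satisfies $h'/h=e^{-\zeta^2}/\zeta$. We choose $c_0>0$ so that $h(x)\to1$ as $x\to+\infty$. Take a smooth radial probability density which is positive exactly on the open unit disc, and write its convolution with $\log|\zeta|$ as $\log|\zeta|+U(\zeta)$. Then $U>0$ in that disc and $U=0$ outside it. The function $\Gamma_j(\zeta)=\log|h(\zeta)|+U(e^{\ell_j}\zeta)$ is smooth and subharmonic, and on every horizontal strip
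\begin{equation}\label{gam}
|\nabla^k\Gamma_j(\zeta)|\leq C_k\,\ell_j\,e^{k\ell_j}e^{-x^2/2},\qquad k\geq0 .
\end{equation}
Since $m_j/\ell_j\to\infty$, the series
\begin{equation}\label{Phi}
\Phi(\zeta)=\sum_{j\geq j_0}\ \sum_{p\in\PP_j}\ \sum_{n\in\IZ}2^{-n}\epsilon_p\,\Gamma_j(\zeta-p-n)
\end{equation}
converges in $C^\infty(\IC)$. We have $\Delta\Phi>0$ on the holes, $\Delta\Phi=0$ on $K$, $\Phi(\zeta+1)=\Phi(\zeta)/2$, and
\begin{equation}\label{small}
|\Phi|+|\nabla\Phi|+|\nabla^2\Phi|\leq\varepsilon_02^{-x}\quad\text{for }|y|\leq Y,
\end{equation}
where $\varepsilon_0\to0$ as $j_0\to\infty$.

Finally, fix a smooth nondecreasing function $\Lambda$ on $\IR$ which vanishes on $(-\infty,0]$, equals $e^{-1/q}$ for $0<q\leq1$, and is constant on $[2,\infty)$. Put
$$
q(\zeta,t)=y^2+4^xt^2-R^2,\qquad\Psi=2^{-x}\Lambda(q),\qquad F=\Phi+\Psi .
$$
Then $q\circ\gamma=q$ and $F\circ\gamma=F/2$. The set $\Sigma=\Pi(\{v=F,\ q\leq0\})$ is compact and connected.

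\begin{Proposition}\label{dom}
If $j_0$ is large, there is a smooth bounded pseudoconvex domain $\Omega\Subset\IC^*\times\IC$ which is contained in $\Pi(\{v>F\})$, coincides with that set near $\Sigma$, and is strictly pseudoconvex at every point of $\partial\Omega\setminus\Sigma$.
\end{Proposition}

From now on $\Omega$ is this domain. Its weakly pseudoconvex points are parametrized by the closed $\gamma$-invariant set
$$
\KK=\{(\zeta,t)\in\IR^3:\ \zeta\in K,\ q(\zeta,t)\leq0\}.
$$

\begin{Notation}
Elements of $L^2(\KK)$ are extended by zero to $\IR^3$. Consider the divergence free, $\gamma$-invariant vector fields
$$
X_1=\partial_x+\Phi_y\partial_t,\qquad X_2=\partial_y-\Phi_x\partial_t,\qquad L_0=\tfrac12(X_1-iX_2)=\partial_\zeta+i\Phi_\zeta\partial_t .
$$
The analogue of the limiting form of \cite{BG} is $\mathfrak d(V,V')=\sum_{i=1}^2\la X_iV,X_iV'\ra$, on the domain
$$
\WW=\{V\in L^2(\IR^3):\ X_1V,X_2V\in L^2(\IR^3),\ V=0\text{ a.e. in }\IR^3\setminus\KK\}.
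$$
We shall see that $L_0\WW$ is a closed subspace of $L^2(\KK)$. Let $\BB$ be the orthogonal projection of $L^2(\KK)$ onto its orthogonal complement.
\end{Notation}

The operator $\BB$ is a high frequency limit of $B$. To state this, let $\xi_j=2^{m_j+2\ell_j}$ and
\begin{equation}\label{hj}
h_j(\zeta)=\prod_{j_0\leq k\leq j}\ \prod_{p\in\PP_k}\ \prod_{|n|\leq\ell_j}h(\zeta-p-n)^{\xi_j2^{-n}\epsilon_p},\qquad E_j(\zeta,w)=e^{i\xi_jw}h_j(\zeta).
\end{equation}
All exponents are positive integers, because $\epsilon_p\in2^{-m_k-\ell_k}\IZ$ for $p\in\PP_k$. So $E_j$ is entire. Put $\varrho=v-\Phi(\zeta)$. For $\eta\in C_c^\infty(\IR^3)$ let $\tilde\eta=\eta+i\varrho\,\partial_t\eta$, and define $S_j\eta\in C^\infty(\overline\Omega)$ by
$$
S_j\eta(z)=\sqrt{2\xi_j}\sum_{\Pi(\zeta,w)=z}\frac{E_j\,\tilde\eta}{\JJ}(\zeta,w).
$$

\begin{Proposition}\label{wall}
For all $\eta,\eta'\in C_c^\infty(\IR^3)$ one has, as $j\to\infty$,
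$$
\la S_j\eta,S_j\eta'\ra\to\la1_\KK\eta,1_\KK\eta'\ra,\qquad
\la BS_j\eta,S_j\eta'\ra\to\la\BB1_\KK\eta,1_\KK\eta'\ra .
$$
\end{Proposition}

Both propositions are proved in Section \ref{proofs}, as is our main result:

\begin{Theorem}\label{main}
Let $\sigma\in(0,1/2)$. If $j_0$ is sufficiently large, the smooth bounded pseudoconvex domain $\Omega\subset\IC^2$ has the following properties.\\
{\rm a)} $B$ and $N$ are bounded from $W^{s+\varepsilon}$ to $W^s$ for all $s\geq0$ and $\varepsilon>0$. In particular, both are globally regular.\\
{\rm b)} For no $s>\frac12+\sigma$ does $B$ map $W^s(\Omega)$ into itself. In particular, neither $B$ nor $N$ is exactly regular.
\end{Theorem}

The Diederich--Forn{\ae}ss index of a domain is the supremum of all $a\in(0,1)$ such that $-(-\rho)^a$ is plurisubharmonic in the domain for some smooth defining function $\rho$.

\begin{Corollary}
There is a smooth bounded pseudoconvex domain in $\IC^2$ which is globally regular and has Diederich--Forn{\ae}ss index less than one.
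\end{Corollary}

\begin{proof}
Liu and Straube \cite{LS} proved that a smooth bounded pseudoconvex domain in $\IC^2$ of index one satisfies (A). Now apply Theorem \ref{main}.
\end{proof}

For Theorem \ref{main} a) we conjugate $Q$ by a weight of size $|\xi|^{s+o(1)}$, where $\xi$ is dual to $t$. The weight varies with $x$ only where the Aharonov--Bohm effect compensates for this. For part b) we follow Barrett \cite{Bar} in passing a hypothetical Sobolev estimate to a limit operator, which here is $\BB$. The estimate forces the Green operator of $(\mathfrak d,\WW)$ to decay quickly in $x$, and an explicit subsolution in $\WW$ shows that it does not.

\begin{Remark}
1. The interior $K^\circ$ of $K$ is not Kac regular. Indeed, $K\setminus K^\circ$ is a null set containing the segments $\{n\}\times[-Y,Y]$, $n\in\IZ$. The function $P$ in \eqref{P} below is small in $W^{1}_{\rm loc}(\IC)$. So a suitable cutoff of $(e^{-\alpha x}-P)_+$ belongs to $W^1(\IC)$, vanishes a.e.\ outside $K^\circ$, and has a nonzero trace on one of the segments. It is therefore not in $W^{1}_0(K^\circ)$, and \cite[Proposition 2.11]{BG} applies. The proof of part b) depends on this phenomenon: a Dirichlet condition over the segments would decouple the slabs $n<x<n+1$.\\
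2. We make no claim about exact estimates for $s\leq1/2$, and we do not know whether (C) implies (B).
\end{Remark}

\section{Proof of Lemma \ref{arith}}\label{seclem}

\begin{proof}[Proof of Lemma \ref{arith}]
Call $a\in[1,4]$ \emph{sparse} if $\sum_{n=0}^{\ell-1}\sin^2(\pi2^na)<\ell/100$, and let $p_n(a)=\lfloor2^na+1/2\rfloor$. The difference $p_{n+1}-2p_n$ always lies in $\{-1,0,1\}$, and it is zero if $\dist(2^na,\IZ)<1/4$. For sparse $a$ it is thus nonzero for at most $\ell/50$ indices $n<\ell$. Hence the number of values which $p_\ell$ takes on sparse numbers is at most
$$
4\sum_{k\leq\ell/50}\binom\ell k2^k\leq4\cdot20^{\ell/50}\Big(1+\frac1{10}\Big)^\ell\leq2^{\ell/3}
$$
for large $\ell$. Suppose that the asserted inequality fails for $\theta\in[1,2)$ and some $\tau\in[1,2]$. Then $\tau$ and $\theta\tau$ are sparse, and $p=p_\ell(\tau)\geq2^\ell$ and $p'=p_\ell(\theta\tau)$ satisfy $|\theta-p'/p|\leq\frac32\,2^{-\ell}$. This excludes at most $4\cdot2^{2\ell/3}$ of the $2^\ell$ elements of $[1,2)\cap2^{-\ell}\IZ$.
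\end{proof}

\section{Proofs of main results}\label{proofs}

\subsection{Proof of Proposition \ref{dom}}

In the coordinates $(\zeta,t)$, the $(1,0)$ tangent bundle of the hypersurface $\{v=F\}$ is spanned by the invariant vector field
\begin{equation}\label{L}
L=\partial_\zeta+\frac{iF_\zeta}{1-iF_t}\,\partial_t=L_0+b\,\partial_t,\qquad b=iL\Psi=\frac{iL_0\Psi}{1-i\Psi_t}.
\end{equation}
These identities follow from $L\bar w=0$, that is, from $Lt=iLF$. The same relation gives
\begin{equation}\label{comm}
[L,\bar L]=2\lambda D,\qquad\text{where }D=-i\partial_t,\quad\lambda=\tfrac12(L\bar L+\bar LL)F .
\end{equation}
Write $\Hess f$ for the Euclidean Hessian of $f$ on $\IR^3$, evaluated on $(L,\bar L)$. The Levi form of $F-v$ in the direction $L$ is
$$
\Hess F=L\bar LF-F_t\,L\bar Lt=(1+F_t^2)\lambda .
$$
On $\{q\leq0\}$ it equals $\Phi_{\zeta\bar\zeta}\geq0$.

Choose first $q_0>0$ small and then $j_0$ large. We have $q_{\zeta\bar\zeta}\geq1/2$, and $2^x|Lt|$ is small on $\{q\leq q_0\}$ by \eqref{small} and \eqref{L}. So $\Hess\,q\geq1/4$ there. For $0<q\leq q_0$ we have $L\log\Psi=q^{-2}Lq-\frac12\log2$, and therefore
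$$
\frac{\Hess\Psi}{\Psi}=|L\log\Psi|^2+\frac{\Hess\,q}{q^2}-\frac{2|Lq|^2}{q^3}\geq(1-4q)|L\log\Psi|^2+\frac1{4q^2}-2q .
$$
As $\Hess\,\Phi=\Phi_{\zeta\bar\zeta}\geq0$, we obtain
\begin{equation}\label{levi}
(1+F_t^2)\lambda\geq\frac{|L\Psi|^2}{2\Psi}+\frac{\Psi}{8q^2}>0\qquad\text{for }0<q\leq q_0 .
\end{equation}

It remains to close up the domain. The function
$$
\hat q=q+4^xv^2-q_0/2=(2\pi)^{-2}\log^2|z_1|+|z_2|^2-R^2-q_0/2
$$
is a strictly plurisubharmonic exhaustion of $\IC^*\times\IC$. Let $\rho_0=2^x(F-v)$. On $\{\rho_0=0,\,q\leq q_0\}$ we have $4^xv^2\leq(\varepsilon_0+e^{-1/q_0})^2\leq q_0/4$. Thus $\hat q<0$ on $\Sigma$, and $q_0/4\leq q\leq q_0/2$ on the compact corner $\{\rho_0=\hat q=0\}$. By \eqref{levi}, $\rho_1=e^{A\rho_0}-1$ is strictly plurisubharmonic near the corner if $A$ is large. Moreover, near the corner both $\rho_1$ and $\hat q$ have a positive derivative along $y\partial_y+t\partial_t-2^{-x}\partial_v$.

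Let $\rho\geq\max(\rho_1,\hat q)$ be a regularized maximum with a small regularization parameter. Along $\{\rho=0\}$ it agrees locally with $\rho_1$ or with $\hat q$, except near the corner. There it is strictly plurisubharmonic and has nonzero gradient. We take for $\Omega$ the component of $\{\rho<0\}$ whose boundary contains $\Sigma$. \qed

\subsection{Proof of Proposition \ref{wall}}

We begin with a description of $\WW$.

\begin{Lemma}\label{Wlem}
If $V\in L^2(\KK)$ and $L_0V\in L^2(\IR^3)$ in the sense of distributions on $\IR^3$, then $V\in\WW$, $L_0V\in L^2(\KK)$, and
\begin{equation}\label{poin}
4\|L_0V\|^2=\mathfrak d(V,V)\geq(2R)^{-2}\|V\|^2 .
\end{equation}
Compactly supported elements are dense in $\WW$, and $L_0\WW$ is closed.
\end{Lemma}

\begin{proof}
Cutoffs in $x$ approximate $V$ in the graph norm of $L_0$, so we may assume that $V$ has compact support. For a.e.\ $\xi$, the Fourier transform $u=\hat V(\cdot,\xi)$ with respect to $t$ has compact support and satisfies $u,\partial_\zeta u\in L^2(\IC)$. Hence $u\in W^1(\IC)$. With
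\begin{equation}\label{mag}
\nabla_\xi=(\partial_x+i\xi\Phi_y,\ \partial_y-i\xi\Phi_x),
\end{equation}
integration by parts gives
$$
4\|(\partial_\zeta-\xi\Phi_\zeta)u\|^2=\|\nabla_\xi u\|^2+\xi\int\Delta\Phi\,|u|^2 .
$$
The last integral is zero, since $u=0$ a.e.\ on the holes. Integrating in $\xi$ we get $V\in\WW$ and the equality in \eqref{poin}. The inequality follows from $\|V\|^2=-2\re\la X_2V,yV\ra$. Finally, $X_iV=0$ a.e.\ outside $\KK$ by Lemma \ref{chain}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{wall}]
\emph{Step 1: the wall.} Let $a_j=|h_j|e^{-\xi_j\Phi}$, and let $c_j=h_j/|h_j|$ off the zeros of $h_j$. Then
$$
E_j=e^{i\xi_jt-\xi_j\varrho}\,c_j\,a_j .
$$
By \eqref{gam}, the terms of \eqref{Phi} which do not occur in \eqref{hj} contribute
$$
O\big(\xi_je^{-\ell_j^2/4}\big)+O\Big(\xi_j\sum_{k>j}k^4\ell_k2^{-m_k}\Big)=o(1)
$$
to $\xi_j\Phi$, locally uniformly. Here we used $\xi_j2^{-m_{j+1}}=2^{-\ell_j}$. Consequently
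$$
a_j=\exp\Big(o(1)-\xi_j\sum2^{-n}\epsilon_p\,U\big(e^{\ell_k}(\zeta-p-n)\big)\Big),
$$
where the sum runs over the indices in \eqref{hj}. Thus $a_j\leq1+o(1)$ locally uniformly on $\IC$, $a_j\to1$ locally uniformly on $K$, and $a_j\to0$ at every point of a hole.

Let $\widetilde\Omega=\Pi^{-1}(\Omega)$. On this set $\varrho>\Psi\geq0$. For fixed $(\zeta,t)$ and all small $\varrho>0$, the corresponding point of $\IC^2$ lies in $\widetilde\Omega$ if and only if $q(\zeta,t)\leq0$. Define isometries
$$
e_j:L^2(\KK)\longrightarrow L^2(\IC^2),\qquad e_jf=\sqrt{2\xi_j}\,1_{\{\varrho>0\}}\,e^{i\xi_jt-\xi_j\varrho}c_j\,f .
$$
Taking $\xi_j\varrho$ as a new variable, we find by dominated convergence that
\begin{equation}\label{asym}
\big\|\sqrt{2\xi_j}\,1_{\widetilde\Omega}E_j\tilde\eta-e_j(1_\KK\eta)\big\|\to0 .
\end{equation}
For $H\in L^2(\Omega)$, a change of variables gives
\begin{equation}\label{unfold}
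\la H,S_j\eta\ra=\sqrt{2\xi_j}\int_{\widetilde\Omega}\JJ\,(H\circ\Pi)\,\overline{E_j\tilde\eta}.
\end{equation}
As $\JJ\circ\gamma=2\JJ$, it follows that
$$
\la S_j\eta,S_j\eta'\ra=\sum_n2^{-n}\big\la(e_j1_\KK\eta)\circ\gamma^n,\ e_j1_\KK\eta'\big\ra+o(1),
$$
where $n$ runs through a fixed finite set. A term with $n\neq0$ contains the factor $e^{i(2^{-n}-1)\xi_jt}$. After integration in $\varrho$, it tends to zero by the Riemann--Lebesgue lemma in $t$ and dominated convergence in $\zeta$. This proves the first assertion.

By separability, every subsequence has a further subsequence along which
$$
\la BS_j\eta,S_j\eta'\ra\to\la\BB'1_\KK\eta,1_\KK\eta'\ra\qquad\text{for all }\eta,\eta',
$$
for some self-adjoint contraction $\BB'$ on $L^2(\KK)$. We have to show $\BB'=\BB$.\vspace{1mm}

\emph{Step 2: $1-\BB'$ takes values in $L_0\WW$.} A direct computation gives $\partial_{\bar w}\tilde\eta=O(\varrho)$ and $\partial_{\bar\zeta}\tilde\eta=\bar L_0\eta+O(\varrho)$. Since $E_j/\JJ$ is holomorphic,
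$$
\dbar S_j\eta=S_j(\bar L_0\eta)\,d\bar\zeta+o(1)\quad\text{in }L^2(\Omega).
$$
The form $d\bar\zeta$ is bounded on $\Omega$. So Theorem \ref{facts} a) yields
$$
\limsup_j\|(1-B)S_j\eta\|\leq C\|1_\KK\bar L_0\eta\|,
$$
with $C$ independent of $\eta$. For $f\in L^2(\KK)$ we conclude that
$$
|\la(1-\BB')f,\eta\ra|\leq C\|f\|\,\|1_\KK\bar L_0\eta\|\qquad\text{for all }\eta\in C_c^\infty(\IR^3).
$$
By the Riesz representation theorem, there is $V\in L^2(\KK)$ with $(1-\BB')f=L_0V$ as distributions on $\IR^3$. Lemma \ref{Wlem} shows that $V\in\WW$.\vspace{1mm}

\emph{Step 3: $\BB'$ vanishes on $L_0\WW$.} Let $V\in\WW$ have compact support, let $f=L_0V$, and let $\eta\in C_c^\infty(\IR^3)$. The functions $H_j=\JJ\cdot(BS_j\eta)\circ\Pi$ are holomorphic on $\widetilde\Omega$, and bounded in $L^2(\widetilde\Omega\cap\{|x|\leq n\})$ for each $n$. By \eqref{asym}, \eqref{unfold} and approximation of $f$ in $L^2$,
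$$
\la\BB'1_\KK\eta,f\ra=\lim_j\int_{\widetilde\Omega}H_j\,\overline{e_jf}.
$$
Choose $\varrho_0>0$ so that the points over $\supp V$ with $0<\varrho<\varrho_0$ lie in $\widetilde\Omega$. The limit does not change if we replace $f$ by $f/a_j$ and integrate only over $\varrho<\varrho_0$. The integral then becomes
$$
\sqrt{2\xi_j}\int_0^{\varrho_0}e^{-2\xi_j\varrho}\int_{\IR^3}\frac{H_j}{E_j}\big(\zeta,t+i\Phi(\zeta)+i\varrho\big)\,\overline{L_0V}\ dx\,dy\,dt\ d\varrho .
$$
The function $E_j$ has no zeros over $K$. So for fixed $\varrho$ the quotient is smooth near $\supp V$, and it is annihilated by $\bar L_0$. Hence the inner integral is zero. Thus $\BB'L_0V=0$, and by density this holds for all $V\in\WW$.

By Step 3 and self-adjointness, the range of $\BB'$ is orthogonal to $L_0\WW$. Together with Step 2 this gives $\BB'=\BB$.
\end{proof}

\subsection{Proof of Theorem \ref{main} a)}

We first prove some estimates on the slab $\{|x|\leq2,\ |y|\leq Y\}\subset\IR^3$. Fix a smooth function $\kappa$ of $q$ which is $0$ for $q\leq q_0/2$ and $1$ for $q\geq q_0$, and put
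$$
T_0=2^{-x}\partial_t,\qquad T=\kappa T_0,\qquad \EE(g)=\|g\|^2+\|Lg\|^2+\|\bar Lg\|^2+\|Tg\|^2 .
$$
On the slab, the coefficients of these vector fields do not depend on $t$ outside a bounded $t$-interval. Let $\mu=\lambda$ where $q<q_0$, and $\mu=1$ elsewhere. From \eqref{L}, \eqref{levi} and the formula for $\Psi$ we get, on the slab,
\begin{gather}
|b|^2+|L_0\Psi|^2\leq C\Psi\mu,\qquad|\nabla\Psi|^2+|\nabla^2\Psi|^2+|\nabla\kappa|^2\leq C\mu,\label{mu1}\\
\mu\geq c\,\nu^22^{-\nu}\quad\text{on }\{\Psi\geq2^{-\nu}\},\qquad\nu=0,1,2,\dots\label{mu2}
\end{gather}
For \eqref{mu2}, note that $\mu\geq c\Psi(1+|\log\Psi|)^2$.

Choose even smooth functions $\phi_j:\IR\to[0,1]$ which equal $1$ for $1\leq|\tau|\leq2^{\ell_j}$, are supported in $1/2\leq|\tau|\leq2^{\ell_j+1}$, and have derivatives bounded uniformly in $j$. Set
$$
G_j(\tau)=\phi_j(\tau)\big(\sin^2(\pi\tau)+\sin^2(\pi\theta_j\tau)\big).
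$$

\begin{Lemma}\label{bdry}
Let $g$ be a Schwartz function supported in the slab.\\
{\rm a)} If $\beta\in C_c^\infty(\IR\setminus\{0\})$ and $g_\nu=\beta(2^{-\nu}D)g$, then
$$
\sum_{\nu\geq0}\Big(\|Lg_\nu\|^2+\|\bar Lg_\nu\|^2+2^\nu\int\mu|g_\nu|^2\Big)\leq C_\beta\,\EE(g).
$$
{\rm b)} If $a$ is smooth, vanishes for large $|t|$ and satisfies $|a|^2\leq C\mu$, then $\|\la D\ra^{1/2}(ag)\|^2\leq C_a\,\EE(g)$.\\
{\rm c)} One has
$$
\sum_{j\geq j_0}j^6\int_{\{x\in I_j\}}\big|G_j(2^{-m_j}D)g\big|^2\leq C\,\EE(g).
$$
\end{Lemma}

\begin{proof}
a) The first two terms are handled by Lemma \ref{LP}. Let $\tilde g_\nu$ be formed with $\beta(\xi)/\xi$ in place of $\beta$, so that $2^\nu g_\nu=D\tilde g_\nu$. By \eqref{comm},
$$
2^{\nu+1}\la\lambda g_\nu,g_\nu\ra=\la[L,\bar L]\tilde g_\nu,g_\nu\ra .
$$
One integration by parts and the bound on the first two terms give $\sum_\nu2^\nu|\la\lambda g_\nu,g_\nu\ra|\leq C\EE(g)$. Lemma \ref{LP} also gives
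$$
\sum_\nu2^\nu\|\kappa g_\nu\|^2\leq C\|\la D\ra(\kappa g)\|^2+C\|g\|^2\leq C\EE(g).
$$
Now use $\mu\leq\lambda+C\kappa^2$.

For the remaining parts, take $\beta$ real and supported in $1/2\leq|\xi|\leq2$, with $\sum_{\nu\geq0}\beta(2^{-\nu}\xi)^2=1$ for $|\xi|\geq1$.

b) By Lemma \ref{LP}, the left side is at most $C\sum_\nu2^\nu\|ag_\nu\|^2+C\|g\|^2$. Apply a).

c) Denote the left side by $\mathcal G(g)$. We first show that
\begin{equation}\label{model}
\mathcal G(g)\leq C\big(\|L_0g\|^2+\|\bar L_0g\|^2\big).
\end{equation}
Let $S$ be one of the squares of side $d_j$, let $p\in S$ be a marked point, and let $u$ be smooth on $S$. On the annulus $A=\{d_j/16<|\zeta-p|<d_j/8\}$, the connection \eqref{mag} has holonomy $e^{\pm2\pi i\xi\epsilon_p}$ along each circle about $p$. Fourier expansion on these circles gives the Aharonov--Bohm inequality (see \cite{LW} and \cite[Lemma 3.2]{CF})
$$
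\int_A|\nabla_\xi u|^2\geq\dist(\xi\epsilon_p,\IZ)^2\int_A\frac{|u|^2}{|\zeta-p|^2}.
$$
The Poincar\'e inequality for $|u|$ and the bound $|\nabla|u||\leq|\nabla_\xi u|$ give
$$
\int_S|u|^2\leq C\int_A|u|^2+Cd_j^2\int_S|\nabla_\xi u|^2 .
$$
Hence $d_j^{-2}\sin^2(\pi\xi\epsilon_p)\int_S|u|^2\leq C\int_S|\nabla_\xi u|^2$. We sum over $p$, $S$ and $j$, and use $d_j^{-2}\geq j^6$ and $0\leq G_j\leq2$. Plancherel's theorem in $t$ then proves \eqref{model}.

To pass from $L_0$ to $L$, write $\mathcal G(g)=\sum_\nu\mathcal G(g_\nu)$. Only indices $j$ with $m_j\leq\nu+2$ contribute to $\mathcal G(g_\nu)$, and these satisfy $j^3\leq C\nu$. Let $\chi:\IR\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put $g_\nu'=\chi(2^\nu\Psi)g_\nu$. By \eqref{mu2},
$$
\mathcal G(g_\nu)\leq2\mathcal G(g'_\nu)+C\nu^2\|g_\nu-g_\nu'\|^2\leq2\mathcal G(g'_\nu)+C2^\nu\int\mu|g_\nu|^2 .
$$
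Moreover,
$$
L_0g_\nu'=2^\nu\chi'(2^\nu\Psi)(L_0\Psi)g_\nu+\chi(2^\nu\Psi)(Lg_\nu-b\,\partial_tg_\nu).
$$
On the support of this function $\Psi\leq2^{1-\nu}$, so \eqref{mu1} implies
$$
\|L_0g'_\nu\|^2\leq C\|Lg_\nu\|^2+C2^\nu\int\mu\big(|g_\nu|^2+|2^{-\nu}Dg_\nu|^2\big).
$$
The same holds with $\bar L_0$ and $\bar L$. We apply \eqref{model} to $g_\nu'$ and sum over $\nu$, using a) for $\beta(\xi)$ and for $\xi\beta(\xi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} a)]
We shall prove that for every integer $k\geq2$
\begin{equation}\label{goal}
\|Nf\|_{k-1}\leq C_k\|f\|_{k+1},\qquad f\in W^{k+1}.
\end{equation}
This suffices. Indeed, $N$ and $B=1-\dbar^*N\dbar$ are then bounded from $W^{k+4}$ to $W^k$ for all $k$, and they are bounded on $L^2$. By interpolation they map $W^{s+4s/k}$ to $W^s$ for $0\leq s\leq k$, and $k$ is arbitrary. So let $k$ be fixed.\vspace{1mm}

\emph{Step 1: the weight.} Choose smooth functions $\vartheta_j:\IR\to[0,1]$ which equal $1$ to the left of $I_j$ and $0$ to its right, with $|\vartheta_j'|\leq Cj^2$. Let
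$$
A_j(x,\xi)=\sum_{n\in\IZ}\vartheta_j(x-n)\,G_j(2^{-m_j-n}\xi).
$$
The sum is locally finite, and $A_j(x+1,2\xi)=A_j(x,\xi)$.

Let $0\leq x\leq1$ for the rest of this step. Only terms with $n\geq0$ occur, and $\vartheta_j(x-n)=1$ for $n\geq1$. Hence $A_j=0$ for $|\xi|\leq2^{m_j-1}$, and
$$
|\partial_\xi A_j|\leq C2^{-m_j},\qquad|\partial_\xi^2A_j|\leq C4^{-m_j},\qquad\partial_xA_j=\vartheta_j'(x)\,G_j(2^{-m_j}\xi).
$$
If $|\xi|\geq2^{m_j+\ell_j}$, the numbers $2^{-m_j-n}|\xi|$ with $n\geq1$ include $\tau,2\tau,\dots,2^{\ell_j-1}\tau$ for some $\tau\in[1,2)$. So in this range $A_j\geq\ell_j/100$, by Lemma \ref{arith}.

Fix a smooth $\varsigma:\IR\to[0,1]$ with $\varsigma(0)=0$ and $\varsigma=1$ on $[1,\infty)$. For $j_0\leq j_1\leq j_2$ define
$$
\varphi=\Big(k+\frac12\Big)\log2\sum_{j=j_1}^{j_2}3\ell_j\,\varsigma\Big(\frac{100A_j}{\ell_j}\Big).
$$
The $j$th summand is $0$ for $|\xi|\leq2^{m_j-1}$, and it is $m_{j+1}-m_j$ for $|\xi|\geq2^{m_j+\ell_j}$. The intermediate ranges are disjoint for different $j$. On the $j$th of them, $2^{-m_j}\la\xi\ra^{1/2}\leq C/j$. Since $m_{j+1}/m_j\to1$, we obtain
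\begin{gather}
1\leq e^\varphi\leq C\la\xi\ra^{k+1},\qquad|\partial_\xi\varphi|\leq\frac C{j_1}\la\xi\ra^{-1/2},\qquad|\partial^2_\xi\varphi|\leq\frac C{j_1}\la\xi\ra^{-1},\label{w1}\\
|\partial_x\varphi|\leq\frac C{j_1}\sum_jj^3\,1_{I_j}(x)\,G_j(2^{-m_j}\xi),\label{w2}
\end{gather}
with $C$ independent of $j_1$ and $j_2$. Also, $\varphi$ increases with $j_2$, and
\begin{equation}\label{w3}
\lim_{j_2\to\infty}e^\varphi\geq c(j_1)\la\xi\ra^k,\qquad c(j_1)>0 .
\end{equation}
Let $\omega=e^{\varphi(x,D)}$ be the corresponding Fourier multiplier in $t$. Its symbol is smooth and is constant for large $|\xi|$.

We now suppress $x$ and compute commutators on $L^2(\IR_t)$. By \eqref{w1},
$$
|\varphi(\xi)-\varphi(\xi')|\leq C\log(2+|\xi-\xi'|):
$$
use the bound on $\partial_\xi\varphi$ if $|\xi-\xi'|\leq\frac12\la\xi\ra^{1/2}$, and the bound on $e^\varphi$ otherwise. Put $\Theta=e^{\pm(\varphi(\xi)-\varphi(\xi'))}-1$. Taylor's formula at $\xi$, together with \eqref{w1}, gives
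$$
|\Theta|+\big|\xi'\Theta\mp\xi\,\partial_\xi\varphi(\xi)\,(\xi-\xi')\big|\leq\frac C{j_1}\la\xi-\xi'\ra^{C}.
$$
For $a\in C_c^\infty(\IR)$, the operator $\omega^{\pm1}a\,\omega^{\mp1}-a$ has the kernel $(2\pi)^{-1}\Theta\,\hat a(\xi-\xi')$ in the Fourier variables. So Young's inequality yields
\begin{align}
\|(\omega^{\pm1}a\,\omega^{\mp1}-a)g\|&\leq\frac{C_a}{j_1}\|g\|,\label{c1}\\
\|(\omega^{\pm1}a\,\omega^{\mp1}-a)\partial_tg\|&\leq\frac{C_a}{j_1}\Big(\|g\|+\big\|\la D\ra^{1/2}\big((\partial_ta)g\big)\big\|\Big).\label{c2}
\end{align}
The constants are uniform on bounded subsets of $C_c^\infty(\IR)$, and one may add to $a$ any term independent of $t$.\vspace{1mm}

\emph{Step 2: conjugation of $Q$.} We use the coordinates $(\zeta,t,r)$, where $r=v-F(\zeta,t)$. The vector fields $L$, $T$, $T_0$ are extended by the same formulae in these coordinates. Then $\bar L$ and
$$
M=2^{-x}\Big(\partial_r-\frac{i}{1+iF_t}\,\partial_t\Big)
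$$
span the $(0,1)$ vectors, while $L,\bar L,M,T_0$ span all complex vectors. All of these fields are $\gamma$-invariant. We take $L^2$-norms over $\Pi(\{r>0,\ |y|<Y\})$, that is, over $0\leq x<1$ with the density $|\JJ|^2$. The operator $\omega$ preserves invariant functions, since $\varphi(x+1,2\xi)=\varphi(x,\xi)$. It is self-adjoint, since $\JJ$ does not depend on $t$.

Let $L_1=L/|L|$, $L_2$ be an orthonormal frame of $(1,0)$ vectors on $\IC^*\times\IC$. We identify a $(0,1)$-form $u$ with its components $u_i=u(\bar L_i)$, and let $\omega$ act on each of them. In this step all forms are smooth on $\{r\geq0\}$, supported in $|y|\leq Y$, rapidly decreasing in $(t,r)$ with all derivatives, and satisfy $u_2=0$ for $r=0$. This class is preserved by $\omega^{\pm1}$. Call the operators sending $u$ to
$$
u_i,\quad Lu_i,\quad\bar Lu_i,\quad Mu_i,\quad Tu_i\quad(i=1,2),\qquad T_0u_2
$$
\emph{basic}, and let $\|u\|_*^2$ be the sum of the squared norms of these functions. Call a linear combination of basic operators \emph{admissible} if its coefficients lie in $\IC+C_c^\infty(\IC^*\times\IC)$. We claim that every admissible $Z$ satisfies
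\begin{equation}\label{conj}
\|\omega^{\pm1}Z\omega^{\mp1}g-Zg\|\leq\frac{C_Z}{j_1}\|g\|_* .
\end{equation}

By \eqref{c1} it suffices to treat basic operators. In each of their vector fields, only the coefficient $a$ of $\partial_t$ depends on $t$, and $|\partial_ta|^2\leq C\mu$ by \eqref{L} and \eqref{mu1}. The contribution of $a\,\partial_t$ is therefore controlled by \eqref{c2} and Lemma \ref{bdry} b). The derivatives $\partial_y$ and $\partial_r$ commute with $\omega$. The derivative $\partial_x$ contributes $\mp(\partial_x\varphi)(x,D)g$, which is controlled by \eqref{w2} and Lemma \ref{bdry} c). Here Lemma \ref{bdry} is applied for each fixed $r$, after multiplication by a cutoff in $x$ which equals $1$ on $[0,1]$. After integration in $r$, its right side is at most $C\|g\|_*^2$ by invariance. This proves \eqref{conj}.

Choose real cutoffs $\chi_0,\chi_1$ with $\chi_0=1$ near $\Sigma$ and $\chi_1=1$ near $\supp\chi_0$. We take them supported in a neighbourhood of $\Sigma$ in which $T=0$ and $\Omega=\{r>0\}$. Let $\mathscr D=\dbar\oplus\dbar^*$. Up to terms of order zero, the two components of $\mathscr Du$ are
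$$
\bar L_1u_2-\bar L_2u_1\qquad\text{and}\qquad-L_1u_1-L_2u_2 .
$$
So the components of $Z:=\mathscr D\circ\chi_1$ are admissible. We also have the usual maximal estimate in $\IC^2$,
\begin{equation}\label{max}
\|\chi_1g\|_*\leq C\|Zg\| .
\end{equation}
Indeed, Theorem \ref{facts} a) controls $\chi_1g$ and its $(0,1)$ derivatives. Since $\chi_1g_2$ vanishes on $\partial\Omega$, integration by parts controls all its first derivatives. The formula for $\dbar^*$ then controls $L(\chi_1g_1)$.

Now let $u$ be supported in $\supp\chi_0$, and put $g=\omega u$. For every basic $Z'$, the admissible operator $Z'\circ(1-\chi_1)$ annihilates $\omega^{-1}g$. So \eqref{conj} gives $\|(1-\chi_1)g\|_*\leq Cj_1^{-1}\|g\|_*$. It also gives
$$
Q(u,\chi_1\omega^2u)=\la\omega Z\omega^{-1}g,\ \omega^{-1}Z\omega g\ra=\|Zg\|^2+O(j_1^{-1})\|g\|_*^2 .
$$
In view of \eqref{max}, we can fix $j_1$ so large that
\begin{equation}\label{coer}
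\|\omega u\|_*^2\leq C\re Q(u,\chi_1\omega^2u),
\end{equation}
with $C$ independent of $j_2$. For each $j_2$, the operator $\omega$ is bounded on $L^2$, and hence for $\|\cdot\|_*$ by \eqref{conj}. We may therefore use \eqref{max} and the density statement in Theorem \ref{facts} a). It follows that every $u\in\chi_0\dom(Q)$ satisfies $\|\omega u\|_*<\infty$, $\chi_1\omega^2u\in\dom(Q)$ and \eqref{coer}, and that \eqref{conj} holds for $g=\omega u$.\vspace{1mm}

\emph{Step 3: derivatives in $t$.} Let $f\in W^{k+1}$ and $u=\chi_0Nf$. For all $u'\in\dom(Q)$,
\begin{equation}\label{weak}
Q(u,u')=\la f_0,u'\ra+\la f_1,\mathscr Du'\ra,
\end{equation}
where
$$
f_0=\chi_0f-[\mathscr D,\chi_0]^*\mathscr DNf,\qquad f_1=[\mathscr D,\chi_0]Nf .
$$
The commutator has order zero and vanishes near $\Sigma$. So Theorem \ref{facts} b) gives
\begin{equation}\label{away}
\|f_0\|_{k+1}+\|f_1\|_{k+1}+\|(1-\chi_0)Nf\|_{k+1}\leq C\|f\|_{k+1}.
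\end{equation}
Take $u'=\chi_1\omega^2u$ in \eqref{weak}. By \eqref{coer}, \eqref{conj} and \eqref{w1},
$$
\|\omega u\|_*^2\leq C\big(\|\omega f_0\|+\|\omega f_1\|\big)\|\omega u\|_*\leq C\|f\|_{k+1}\|\omega u\|_* .
$$
We divide by $\|\omega u\|_*$ and let $j_2\to\infty$. By \eqref{w3},
\begin{equation}\label{tder}
\|\la D\ra^ku\|\leq C\|f\|_{k+1}.
\end{equation}
In particular $u\in W^1$, because $\|u\|_*$ controls the remaining first derivatives.\vspace{1mm}

\emph{Step 4: the other derivatives.} By \eqref{max}, the form
$$
Q'(u',u'')=Q(u',u'')+\la\chi_1T_0u',\chi_1T_0u''\ra+\la(1-\chi_1)\nabla u',(1-\chi_1)\nabla u''\ra
$$
is $W^1$-coercive on $W^1\cap\dom(\dbar^*)$. Moreover, $Q'(u,u')$ equals the right side of \eqref{weak} plus $\la T_0u,\chi_1T_0u'\ra$.

Suppose that $u\in W^\tau$ for some $\tau\in[1,k]$. Then \eqref{tder} implies $T_0u\in W^{\tau(1-1/k)}$. To see this, localize in $x$ and extend $u$ across $r=0$ by a higher order reflection, which is bounded for both norms. Then use
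$$
|\xi|\la\Xi\ra^{\tau(1-1/k)}\leq|\xi|^k+\la\Xi\ra^\tau,
$$
where $\Xi$ is the length of the full Fourier variable. Theorem \ref{facts} d) now gives $u\in W^{1+\tau(1-1/k)}$, with the corresponding estimate. Starting at $\tau=1$, the iterates of $\tau\mapsto1+\tau(1-1/k)$ increase to $k$. After finitely many steps we reach $\|u\|_{k-1}\leq C\|f\|_{k+1}$. Together with \eqref{away} this is \eqref{goal}.
\end{proof}

\subsection{Proof of Theorem \ref{main} b)}

Let $1_n$ be the indicator function of $\{n<x<n+1\}$. Over this slab the functions $S_j\eta$ oscillate, in the coordinates of $\Omega$, at a frequency comparable to $2^{-n}\xi_j$. A Sobolev estimate for $B$ therefore becomes a decay estimate for $\BB$.

\begin{Lemma}\label{decay}
If $B$ is bounded on $W^s(\Omega)$ for some $s\in(0,1]$, then
$$
\|1_{n'}\BB1_n\|\leq C2^{-s|n-n'|}\qquad\text{for all }n,n'\in\IZ .
$$
\end{Lemma}

\begin{proof}
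Let $\eta,\eta'\in C_c^\infty(\{q<0\})$ be supported in the slabs with indices $n$ and $n'$, with $\|\eta\|=\|\eta'\|=1$. Below, $C$ does not depend on $n,n',\eta,\eta'$, and $j$ is large depending on them.

On bounded sets of $\zeta$ we have $|E_j|\leq2e^{-\xi_j\varrho}$. By \eqref{small}, $\xi_j\Phi$ varies by at most $C$ on discs of radius $2^n/\xi_j$ centred in the projection of $\supp\eta$. Cauchy's estimate gives, over $\supp\eta$,
$$
|\partial_\zeta E_j|+2^{-x}|\partial_wE_j|\leq C2^{-n}\xi_j\,e^{-\xi_j\varrho}.
$$
The fields $\partial_\zeta$ and $2^{-x}\partial_w$ are invariant and span the $(1,0)$ vectors. Derivatives of $S_j\eta$ which do not fall on $E_j$ stay bounded in $L^2$. Hence $\|S_j\eta\|\leq2$ and $\|S_j\eta\|_1\leq C2^{-n}\xi_j$. By interpolation and the hypothesis,
\begin{equation}\label{up}
\|BS_j\eta\|_s\leq C(2^{-n}\xi_j)^s .
\end{equation}

Next we estimate $\la H,S_j\eta'\ra$ for $H\in W^1(\Omega)$, using \eqref{unfold}. Choose $\varrho_0>0$ so that $\widetilde\Omega$ contains the points with $0<\varrho<\varrho_0$ over a neighbourhood of $\supp\eta'$. The region $\varrho\geq\varrho_0$ contributes $o(1)\|H\|$. In the region $\varrho<\varrho_0$ we write $E_j=(i\xi_j)^{-1}\partial_tE_j$ and integrate by parts in $t$, keeping $\zeta$ and $\varrho$ fixed. Since $|\partial_t(H\circ\Pi)|\leq2^x|\nabla H|\circ\Pi$, this gives
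\begin{equation}\label{down}
|\la H,S_j\eta'\ra|\leq C\delta_j\|H\|_1+o(1)\|H\|,\qquad\delta_j=2^{n'}/\xi_j .
\end{equation}
By extension and mollification, we can write $BS_j\eta=H'+H''$ with
$$
\|H'\|+\delta_j\|H''\|_1\leq C\delta_j^s\|BS_j\eta\|_s\leq C2^{s(n'-n)},
$$
where we used \eqref{up}. In particular, $\|H''\|$ stays bounded as $j\to\infty$. Apply the Cauchy--Schwarz inequality to $H'$ and \eqref{down} to $H''$. Proposition \ref{wall} then yields
$$
|\la\BB1_\KK\eta,1_\KK\eta'\ra|\leq C2^{s(n'-n)}.
$$
As $\{q=0\}$ is a null set, density gives $\|1_{n'}\BB1_n\|\leq C2^{s(n'-n)}$. Since $\BB$ is self-adjoint, we may interchange $n$ and $n'$.
\end{proof}

The next lemma provides a function which passes through all the cross sections $x\in\{1,2,\dots\}$.

\begin{Lemma}\label{sub}
If $j_0$ is large, there are $0\leq V_0\in\WW$, $0\leq g\in C_c^\infty(\IC)$ and $c>0$ such that
\begin{gather}
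\|1_nV_0\|=c\,2^{-(1/2+\sigma)n}\quad\text{for }n\geq1,\label{slow}\\
\mathfrak d(V_0,V')\leq4\int_{\IR^3}g(\zeta)\,V'\quad\text{for all }0\leq V'\in\WW.\label{subsol}
\end{gather}
\end{Lemma}

\begin{proof}
Constants in this proof do not depend on $j_0$. Let $g_0\geq0$ be supported in the unit disc, smooth off the origin, and equal to $-\log|\zeta|$ near the origin. The function $P_j=\min(1,g_0/\ell_j)$ equals $1$ for $|\zeta|\leq e^{-\ell_j}$. It satisfies $\|P_j\|_{W^1(\IC)}\leq C\ell_j^{-1/2}$, and $\Delta P_j\leq C/\ell_j$ as distributions. Since $\sum_jj^4\ell_j^{-1/2}<\infty$, the series
\begin{equation}\label{P}
P(\zeta)=2\sum_{j\geq j_0}\ \sum_{p\in\PP_j}\ \sum_{n\in\IZ}e^{-\alpha n}P_j(\zeta-p-n)
\end{equation}
converges in $W^1_{\rm loc}(\IC)$, and its sum tends to zero there as $j_0\to\infty$. We have $P\geq2e^{-\alpha x}$ on the holes, and $\Delta P\leq Cj_0^{-1}e^{-\alpha x}$ on $\IC$. On the strip $1/4\leq x\leq3/4$, the function $P$ is smooth and its $C^1$-norm is $O(j_0^{-1})$.

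Let $A=(t^2+a^2)^{\sigma/2}$ with $a=\varepsilon_02^{-x}$. By \eqref{small}, the functions $X_it$, $X_i^2t$, $X_ia$, $X_i^2a$ are all $O(a)$ for $|y|\leq Y$. Since $A$ is homogeneous of degree $\sigma<1$ in $(t,a)$, it follows that
$$
|X_i^2A|\leq Ca^\sigma=C\varepsilon_0^\sigma e^{-\alpha x}.
$$
On $\{|y|<\pi/\alpha\}$ define
$$
\psi=e^{-\alpha x}\Big(\frac12+\cos\alpha y\Big)-2A-P .
$$
For large $j_0$,
$$
(X_1^2+X_2^2)\psi\geq\Big(\frac{\alpha^2}2-C\varepsilon_0^\sigma-\frac C{j_0}\Big)e^{-\alpha x}\geq0,
$$
and $\psi>0$ near $(x,y,t)=(1/2,0,0)$. On the other hand, $\psi<0$ if $|y|\geq2\pi/(3\alpha)$, or $2^x|t|\geq1$, or $\zeta$ lies in a hole. So $\psi_+$, extended by zero, belongs to $W^1_{\rm loc}(\IR^3)$ and vanishes a.e.\ outside $\KK$. It is again a subsolution, as one sees by testing with $\eta\min(\nu\psi_+,1)$, where $\eta\geq0$, and letting $\nu\to\infty$.

Put $V_0=\chi(x)\psi_+$, where $\chi\geq0$ is smooth, $\chi=0$ for $x\leq1/4$ and $\chi=1$ for $x\geq3/4$. We have $\psi\circ\gamma=2^{-\sigma}\psi$, the $X_i$ are invariant, and $\gamma$ halves volumes in $\IR^3$. This gives $V_0\in\WW$ and \eqref{slow}. As distributions,
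$$
-(X_1^2+X_2^2)V_0\leq-2\chi'X_1\psi_+-\chi''\psi_+ .
$$
The right side is bounded and has compact support, so it is at most $4g(\zeta)$ for a suitable $g$. This proves the inequality in \eqref{subsol} for $0\leq V'\in C_c^\infty(\IR^3)$. It extends to $0\leq V'\in\WW$ by cutting off and mollifying (Lemma \ref{chain}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} b)]
Suppose that $B$ maps $W^s(\Omega)$ into itself for some $s>1/2+\sigma$. By the closed graph theorem and interpolation with $L^2$, we may assume that $B$ is bounded on $W^s(\Omega)$ and that $s\leq1$. With $g$ from Lemma \ref{sub}, let
$$
f_0=-g*\frac{e^{-\zeta^2}}{\pi\zeta},\qquad f=1_\KK\, f_0(\zeta).
$$
Then $\bar L_0f_0=\partial_{\bar\zeta}f_0=-g$ and $\|1_nf\|\leq Ce^{-n^2/2}$ for all $n\in\IZ$. Write $(1-\BB)f=L_0V$ with $V\in\WW$.

Lemma \ref{decay} gives $\|1_nL_0V\|\leq C2^{-s|n|}$. Multiplication by $e^{-(\bar\zeta-n)^2}$ commutes with $L_0$, and on $\KK$ the modulus of this function is comparable to $e^{-(x-n)^2}$. So \eqref{poin} yields
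\begin{equation}\label{fast}
\|1_nV\|\leq C\big\|e^{-(\bar\zeta-n)^2}V\big\|\leq C\big\|e^{-(\bar\zeta-n)^2}L_0V\big\|\leq C2^{-sn},\qquad n\geq1 .
\end{equation}

On the other hand, polarization in \eqref{poin} shows that
$$
\mathfrak d(V,V')=4\la L_0V,L_0V'\ra=4\la f,L_0V'\ra=4\int g\,\overline{V'},
$$
first for compactly supported $V'\in\WW$ and then for all $V'\in\WW$. By Lemma \ref{chain} we may take $V'=(V_0-\re V)_+$. Then \eqref{subsol} gives
$$
\mathfrak d(V',V')=\mathfrak d(V_0-\re V,V')\leq0 .
$$
Hence $V'=0$ by \eqref{poin}, that is, $0\leq V_0\leq\re V$. Now \eqref{slow} and \eqref{fast} force $s\leq1/2+\sigma$, a contradiction.

The assertion about $N$ follows from Theorem \ref{facts} c).
\end{proof}

\section{Appendix: Some analytic facts}\label{app}

Parts a) and b) of the next theorem are classical results of H\"ormander, Morrey and Kohn; see \cite{FK,Kohn,Str}. Part c) is due to Boas and Straube \cite{BS90}. Part d) is the regularity theorem for coercive boundary problems, proved by difference quotients for integer $\tau$ (cf.\ \cite{KN,FK}) and by interpolation in general.

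\begin{Theorem}\label{facts}
Let $\Omega\subset\IC^2$ be a smooth bounded pseudoconvex domain.\\
{\rm a)} The forms in $\dom(Q)$ which are smooth on $\overline\Omega$ are dense in $\dom(Q)$ for the graph norm. Every $u=\sum u_id\bar z_i\in\dom(Q)$ satisfies
$$
\|u\|^2+\sum_{i,k}\|\partial u_i/\partial\bar z_k\|^2\leq C\,Q(u,u).
$$
For functions $f\in\dom(\dbar)$ one has $Bf=f-\dbar^*N\dbar f$ and $\|f-Bf\|\leq C\|\dbar f\|$.\\
{\rm b)} If $\chi\in C^\infty(\overline\Omega)$ vanishes near the weakly pseudoconvex boundary points, then $\chi N$ is bounded from $W^k$ to $W^{k+1}$ for every integer $k\geq0$.\\
{\rm c)} If $N$ is exactly regular, then so is $B$.\\
{\rm d)} Let $Q'$ be a Hermitian form of first order with smooth coefficients, such that $Q'(u,u)\geq c\|u\|_1^2$ on $\mathcal H=W^1\cap\dom(\dbar^*)$. Let $Z_1,\dots,Z_m$ be differential operators of order at most one with smooth coefficients, and let $\tau\geq0$ and $f_i\in W^\tau$. If $u\in\mathcal H$ satisfies $Q'(u,u')=\sum_i\la f_i,Z_iu'\ra$ for all $u'\in\mathcal H$, then $u\in W^{\tau+1}$ and $\|u\|_{\tau+1}\leq C\sum_i\|f_i\|_\tau$.
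\end{Theorem}

The first statement below is Friedrichs' lemma \cite{Fri}. The others follow from it exactly as for ordinary weak derivatives \cite[Section 7.4]{GT}.

\begin{Lemma}\label{chain}
Let $X$ be a smooth real vector field on $\IR^3$, and let $V,XV\in L^2_{\rm loc}$. Then the standard mollifications $V_\varepsilon$ satisfy $XV_\varepsilon\to XV$ in $L^2_{\rm loc}$. One has $XV=0$ a.e.\ on $\{V=0\}$. If $V$ is real, then $X(V_+)=1_{\{V>0\}}XV$.
\end{Lemma}

\begin{Lemma}\label{LP}
Let $\beta\in C_c^\infty(\IR\setminus\{0\})$ and $a\in\IC+C_c^\infty(\IR)$. For Schwartz functions $g$ on $\IR$,
$$
\|[\beta(2^{-\nu}D),a]g\|\leq C2^{-\nu}\|g\|,\qquad\sum_{\nu\geq0}\|[\beta(2^{-\nu}D),a]\partial_tg\|^2\leq C\|g\|^2,
$$
where $C$ depends only on $\beta$ and on $\|\widehat{a'}\|_{L^1}$.
\end{Lemma}

\begin{proof}
We may assume $a\in C_c^\infty(\IR)$. In the Fourier variables, the commutator has the kernel $(2\pi)^{-1}\hat a(\xi-\xi')\beta_\nu$, where $\beta_\nu=\beta(2^{-\nu}\xi)-\beta(2^{-\nu}\xi')$. We have
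$$
|\beta_\nu|\leq C2^{-\nu}|\xi-\xi'|,\qquad|\xi'|\Big(\sum_\nu|\beta_\nu|^2\Big)^{1/2}\leq C|\xi-\xi'| .
$$
For the second bound, note that only boundedly many $\beta_\nu$ are nonzero, and use the first bound when $|\xi-\xi'|\leq|\xi'|/2$. The inequalities of Minkowski and Young finish the proof.
\end{proof}

\end{document}
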